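\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\title{Center of mass and Mumford semistability of normal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which normal complex surface singularities are semistable in the sense of Mumford. They are the log canonical singularities of multiplicity at most six, except that the strictly log canonical ones of index two must have multiplicity at most five. The proof is a center of mass calculation on a graded model, whose graded pieces are linear systems on a curve with marked points. The delicate part takes place in a thin collar along each marked point.
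\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a local ring of dimension $n$. Mumford \cite[\S 3]{Mu} calls $R$ \emph{semistable} if every ideal $I\subset R[[t]]$ of finite colength satisfies
\begin{equation}\label{def}
e(I)\leq (n+1)!\,\ell(R[[t]]/I),
\end{equation}
where $e$ is the multiplicity and $\ell$ is the length. Regular rings are semistable by Lech's inequality \cite{Le}. Every point of an asymptotically Chow semistable variety is semistable \cite[Proposition 3.12]{Mu}, so (\ref{def}) restricts the singularities that geometric invariant theory allows on the boundary of a moduli space. For reduced curves it singles out smooth points and nodes. For surfaces it excludes some singularities of stable surfaces, a fact used by Wang--Xu \cite{WX} to show that Chow semistable limits need not stabilize. The following problem goes back to Mumford's 1977 paper.

\begin{prob}\label{problem}
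Determine the semistable surface singularities.
\end{prob}

Taking $I=(\m,t)$ shows that the multiplicity $e(R)$ is at most $6$. Mumford found further restrictions, and gave the cones over chains and cycles of at most six lines as examples. Shah \cite{Sh} obtained a list of candidates of small multiplicity, without proving that all of them are semistable. The best results known to us are due to Ma--Smirnov \cite{MS}. Following Odaka's work on K-stability \cite{Od}, they prove that a semistable normal surface singularity is log canonical \cite[Theorem B]{MS}. They also prove semistability for rational double points, certain rational triple points, Mumford's cones, cones over rational normal curves of degree at most six, and most semi-log canonical hypersurfaces of dimension two \cite[Theorem D]{MS}. Sufficiency is the hard direction, since (\ref{def}) must be checked for every ideal.

In this paper we solve Problem \ref{problem} for normal singularities over $\C$. To state the answer we recall the classification of log canonical surface singularities by the exceptional curve of the minimal resolution (\cite[\S 9]{Ka}, \cite[\S 4.1]{KM}). A \emph{fork} is a pair of $(-2)$-curves, each meeting one given curve and nothing else. There are five types.
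\begin{itemize}
\item[$(E)$] A smooth elliptic curve, or a cycle of rational curves (possibly one nodal curve).
\item[$(A)$] A chain of rational curves.
\item[$(D)$] A chain of rational curves with a fork at one end.
\item[$(\widetilde D)$] A chain of rational curves, possibly a single curve, with a fork at each end.
\item[$(T)$] A central rational curve meeting three chains, whose determinants are $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{itemize}
All types except $(E)$ are rational singularities. Type $(\widetilde D)$ consists of the singularities of index two that are not log terminal. Our main result is the following.

\begin{thm}\label{main}
A normal complex surface singularity $R$ is semistable if and only if it is log canonical and
$$e(R)\leq\begin{cases}5&\text{if $R$ has type $(\widetilde D)$,}\\ 6&\text{otherwise.}\end{cases}$$
\end{thm}

\begin{cor}
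A quotient surface singularity is semistable if and only if its multiplicity is at most six. Semistability of a normal surface singularity depends only on its resolution graph.
\end{cor}

\begin{rem}
We quote from \cite{MS} the necessity of log canonicity and the semistability of the double points $E_6,E_7,E_8$. Type $(A)$ and much of type $(E)$ can be deduced from Mumford's cones, and we include them because the proofs are short. The main new cases are $(D)$, $(\widetilde D)$ and $(T)$. We do not treat non-normal singularities.
\end{rem}

The idea of the proof comes from the work of J.~Sun and S.~Sun \cite{SS} on log Riemann surfaces. They compute the center of mass of a cusp embedded by the monomials $z^a$. Deep in the cusp only adjacent monomials interact, and each interval between two of them gives half of its area to each end. So every monomial receives mass $1$, except that the lowest receives $\frac12$. The vacant half is filled by a mass placed at the marked point.

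We read (\ref{def}) in the same way: the area of the surface should be shared among the elements of a basis of $R$, so that none receives more than $1$. After a degeneration $R$ is graded, and its graded pieces are linear systems on a curve with orbifold points. The area between consecutive degrees gives mass $1$ to each order of vanishing, and on average $\frac12$ to the lowest. Along each orbifold point a collar of triangles is left over, and these play the role of the point masses in \cite{SS}. For points of order two or three they fit into the vacant half. For higher orders we have to move mass between neighboring degrees, and in the extreme cases there is no room to spare.

Two other ingredients are classical. The computation of Chow weights of curves by Newton polygons is Mumford's \cite{Mu}. The relation between Chow weights and triangulations supporting a convex function is due, for toric varieties, to Kapranov--Sturmfels--Zelevinsky \cite{KSZ}.

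In Section 2 we carry out the calculation on graded rings. In Section 3 we reduce Theorem \ref{main} to the graded case and prove it for all types except $(T)$. In Section 4 we treat type $(T)$ by explicit triangulations.

\section{Calculation on the graded model}

Let $A=\bigoplus_{j\geq0}A_j$ be a two dimensional graded algebra with $A_0=\C$. We call $j$ the \emph{level}. A \emph{flag ideal} is an ideal $I=\bigoplus I_it^i\subset A[t]$ of finite colength with all $I_i$ homogeneous. The \emph{weight} of $g\in A_j$ is $w(g)=\min\{i: g\in I_i\}$, so $0\leq w(g)\leq w(1)$. Put $A_j^\lambda=\{g\in A_j:w(g)\leq\lambda\}$ and
\begin{equation}\label{PS}
P=\frac{e(I)}6,\qquad S=\ell(A[t]/I)=\sum_jS_j,\qquad S_j=\int_0^\infty\codim A_j^\lambda\,d\lambda .
\end{equation}
A basis of $A_j$ is \emph{adapted} if it contains a basis of every $A_j^\lambda$. Its weights add up to $S_j$. We want to prove $P\leq S$.

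In this section $C$ is a smooth projective curve, $D$ is a $\Q$-divisor of degree $\delta>0$, and
$$A_j=H^0(C,\lfloor jD\rfloor),\qquad k_j=\deg\lfloor jD\rfloor .$$
Let $\eps_p(j)$ be the fractional part of the coefficient of $p$ in $jD$. For $0\neq g\in A_j$ put $x(g)=j$, and let $y_p(g)$ be the coefficient of $p$ in $\operatorname{div}g+jD$. Then $y_p(g)\in\eps_p(j)+\Z_{\geq0}$ and $\sum_py_p(g)=j\delta$.

Fix a large and divisible integer $J$. A \emph{frame} is a finite set of nonzero homogeneous elements $g$ of level at most $2J$, with assigned integers $w(g)\geq 0$ such that $t^{w(g)}g\in I$. We require that it contain $1$, that the weights vanish in levels $\geq J/2$, and that the elements of level $J$ have no common zero. Adapted bases give a frame.

A \emph{monomial} is a formal product $G=\prod g^{\theta_g}$ of elements of the frame, with $\theta_g\geq0$ and $\sum\theta_g=1$. The functions $x,y_p,w$ extend affinely to monomials. Define the convex functions
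$$m(x)=\min\{w(G):x(G)=x\},\qquad W_p(x,y)=\min\{w(G):x(G)=x,\ y_p(G)\leq y\},$$
$$Y_p(x,\lambda)=\min\{y_p(G):x(G)=x,\ w(G)\leq\lambda\}\qquad(\lambda\geq m(x)).$$
For $0\leq x\leq J$ put
\begin{equation}\label{energy}
\begin{split}
E_x(w)&=x\delta\, m(x)+\sum_p\int_0^\infty\big(W_p(x,y)-m(x)\big)\,dy\\
&=x\delta\, m(x)+\int_{m(x)}^\infty\sum_pY_p(x,\lambda)\,d\lambda .
\end{split}
\end{equation}
This is continuous in $x$. Since $\sum_pY_p\leq x\delta$, it can only increase if we discard monomials. It does not change if we adjoin to the frame, as a new element, a monomial with rational exponents and integral level, with its own weight or a larger one. We allow frames enlarged in this way.

\begin{lem}\label{volume}
We have $P\leq\int_0^JE_x(w)\,dx$.
\end{lem}

\begin{proof}
The colength of $I^q$ is the sum over $N,i$ of the codimension $c_q(N,i)$ of $(I^q)_i\cap A_N$ in $A_N$. The nonzero terms have $N,i,c_q(N,i)=O(q)$. By Fatou's lemma it suffices to bound $\limsup q^{-1}c_q(\lfloor qx\rfloor,\lfloor q\lambda\rfloor)$. This is always at most $x\delta$. We show that it is at most $\sum_pY_p(x,\lambda)$ when $0<x\leq J$ and $\lambda>m(x)$.

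Take rational $x'<x$ and $\lambda'<\lambda$ close to $x$ and $\lambda$, and put $Y=\sum Y_p(x',\lambda')p$. For divisible $q_0$, the $q_0$-th powers of suitable monomials span a subspace of $(I^{q_0})_{q_0\lambda'}\cap A_{q_0x'}$ with base divisor $q_0Y$. Let $U$ be the span of two general elements of it. By the base point free pencil trick, for all $M$ beyond a bound independent of $n$,
$$U^n\cdot A_M=H^0\big(C,\lfloor(nq_0x'+M)D\rfloor-nq_0Y\big).$$
Take $n=\lceil q/q_0\rceil$ and $M=\lfloor qx\rfloor-nq_0x'$. For large $q$ this space lies in $(I^q)_{\lfloor q\lambda\rfloor}$ and has codimension $q\deg Y+O(1)$. Now let $(x',\lambda')\to(x,\lambda)$. For $x>J$ the same argument, with $x'=J$ and $\lambda'=0$, gives the bound zero.
\end{proof}

We estimate this integral by triangulations. The \emph{normalized area} of a triangle is twice its area. The \emph{valence} $\val(z)$ of a vertex is the total normalized area of the triangles at $z$. A piecewise linear function $V$ then has integral $\frac16\sum_z\val(z)V(z)$, so valence $6$ corresponds to mass $1$. Let $a_j$ be the least weight of an element of the frame of level $j$.

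\begin{lem}\label{integral}
Suppose $D$ is integral, and in each level the elements of the frame have no common zero. Let $a_j+u_{j,p}(l)$ be the least weight of an element of level $j$ with $y_p\leq l$. Then
$$P\leq\frac\delta6w(1)+\sum_{j\geq1}\Big[j\delta a_j+\sum_p\Big(\frac12u_{j,p}(0)+\sum_{l\geq1}u_{j,p}(l)\Big)\Big].$$
\end{lem}

\begin{proof}
For $j\leq x\leq j+1$ keep only the monomials built from levels $j$ and $j+1$. Then $m$ becomes the linear interpolation of the $a_j$. Cut all unit squares of the quadrant by parallel diagonals. By convexity, $W_p-m$ is bounded by the linear interpolation of the $u_{j,p}(l)$. For $j\geq1$ the vertex $(j,l)$ has valence $3$ if $l=0$, and $6$ otherwise. Now integrate (\ref{energy}).
\end{proof}

The coefficients $\frac12,1,1,\dots$ are those found at a cusp in \cite{SS}. For fractional $D$ we need triangles that cross several levels, and then $m$ may lie below the interpolation of the $a_j$. The next lemma lets us get around this. For the rest of this section $C=\PP^1$. Notice that $E_x(w)$ makes sense for any real function $w$ on the frame.

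\begin{lem}\label{super}
We have $E_x(w+w')\geq E_x(w)+E_x(w')$.
\end{lem}

\begin{proof}
We may assume $x$ is rational. The monomials of level $x$ form a polytope with rational vertices $G_i$. After clearing denominators, their divisors are those of binary forms $f_i$ of a common degree $d$, without common zero. By homogeneity, continuity and adding constants, we may assume the weights $w_i=w(G_i)$ are nonnegative integers. For general constants $\alpha_i,\beta_i$ consider
$$\operatorname{ord}_t\operatorname{Res}\Big(\sum\alpha_it^{w_i}f_i,\ \sum\beta_it^{w_i}f_i\Big).$$
The resultant is a polynomial in the $\alpha_it^{w_i}$ and $\beta_it^{w_i}$, so this order is a minimum of linear forms in $w$. On the other hand, after dividing by $t^{\min w_i}$ the two equations generate a reduction of a monomial ideal at each point $(p,0)$. So the order is $2d\min w_i$ plus twice the areas under the corresponding Newton polygons. Up to the scaling factor this is $2E_x(w)$.
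\end{proof}

Let $\Lambda=\{j:k_j\geq0\}$. For each $p$ let $\cT_p$ be a triangulation of the quadrant $x,y\geq0$, by triangles of bounded width, with vertices
$$(j,\eps_p(j)+l),\qquad j\in\Lambda,\quad l\in\Z_{\geq0}.$$
We write $v_j$ and $v_j'$ for the vertices with $l=0$ and $l=1$. We also fix a point $p_*$ and a set $L\subset\Lambda$, and call the vertices $v_j$ of $\cT_{p_*}$ with $j\in L$ \emph{detached}.

The \emph{collar} is the region under the polygonal line through the lowest non-detached vertices of the successive levels. We require that this line be a union of edges, and that each triangle above it lie between two consecutive levels in $\Lambda$.

For a finitely supported function $c$ on $\Lambda$, let $\bar c(x)$ be its linear interpolation. Let $c_p(x,y)$ be the function which is linear on the triangles of $\cT_p$ and equals $c(j)$ at every vertex of level $j$. It agrees with $\bar c$ above the collar. We define the \emph{mass} $\mu_j$ and the \emph{excess} $e_j$ of level $j$ by
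\begin{equation}\label{mass}
\int x\delta\,\bar c\,dx+\sum_p\iint(c_p-\bar c)\,dx\,dy=\frac16\sum_j\mu_jc(j),\qquad e_j=\mu_j-6(k_j+1).
\end{equation}
The following estimate is the main tool of this paper.

\begin{prop}\label{key}
Suppose the following hold.
\begin{itemize}
\item[(a)] There are $\eta_j>0$, $j\in L$, such that for every $p$ the following piecewise linear function $V_p^\circ$ on $\cT_p$ is convex: it equals $j^2+\eta_j$ at a detached vertex of level $j$, and $j^2$ at the other vertices of level $j$.
\item[(b)] Every vertex $(j,\eps_p(j)+l)$ with $l<k_j$ has valence at most $6$.
\item[(c)] For $j\in L$ we have $k_j\geq1$, and the detached vertex of level $j$ has valence $6+e_j$.
\end{itemize}
Then every flag ideal satisfies
$$6(P-S)\leq\sum_{j\in\Lambda}e_ja_j,\qquad a_j=\min\{w(g):0\neq g\in A_j\}.$$
\end{prop}

\begin{proof}
We take adapted bases as frame. For $j\in L$ we choose the basis so that exactly one element $g_j$ has $y_{p_*}=\eps_{p_*}(j)$, and we call it detached. The others form an adapted basis of a complete linear system of degree $k_j-1$. For $j\in\Lambda$ let $a_j'$ be the least weight of a non-detached element of level $j$.

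Define a piecewise linear function $V_p$ on $\cT_p$ as follows. At a detached vertex it equals $w(g_j)$. At any other vertex $(j,y)$ it is the least weight of a non-detached element of level $j$ with $y_p\leq y$. Put
$$B_x(w)=x\delta\,\bar a'(x)+\sum_p\int_0^\infty\big(V_p(x,y)-\bar a'(x)\big)\,dy .$$

\medskip
\textbf{Claim.} $E_x(w)\leq B_x(w)$ for $0\leq x\leq J$.

\medskip
If the least weight in each level is attained by a non-detached element, and is a convex function of the level, then $m=\bar a'$. In that case the claim follows from $W_p\leq V_p$, which holds since $W_p$ is convex.

In general, let $w^\circ(g_j)=j^2+\eta_j$, and let $w^\circ(g)=j^2$ for the other elements of level $j$. For large $T$ the weight $w+Tw^\circ$ is of the kind just considered, so
$$E_x(w+Tw^\circ)\leq B_x(w+Tw^\circ)=B_x(w)+TB_x(w^\circ).$$
For the weight $w^\circ$, the function $m$ is the interpolation of $j^2$, and $V_p=V_p^\circ$. By (a), $V_p^\circ$ is convex. It is constant in $y$ for large $y$, hence nonincreasing in $y$. It equals $w^\circ(g)$ at $(x(g),y_p(g))$, so it is a lower bound for $W_p$. Thus $E_x(w^\circ)\geq B_x(w^\circ)$. The claim now follows from Lemma \ref{super}.

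\medskip
At a vertex $z$ of level $j$ in $\cT_p$ put $u(z)=V_p(z)-a_j'$. Integrating the claim gives
\begin{equation}\label{levels}
6P\leq\sum_j\Big(\mu_ja_j'+\sum_{z\text{ of level }j}\val(z)u(z)\Big),
\end{equation}
where $z$ runs over the vertices of all the $\cT_p$.

Suppose $j\notin L$. For $\lambda\geq a_j$, the number of vertices of level $j$ with $V_p>\lambda$ is the degree of the base divisor of $A_j^\lambda$. On $\PP^1$ this is at most $\codim A_j^\lambda$. Hence
$$S_j\geq(k_j+1)a_j+\sum u(z).$$
Since $u$ vanishes for $l\geq k_j$, it follows from (b) that the $j$-th term of (\ref{levels}) is at most $6S_j+e_ja_j$.

Suppose $j\in L$. Let $\sum'$ denote the sum over the non-detached vertices. The same argument gives $S_j\geq w(g_j)+k_ja_j'+\sum'u(z)$. By (b) and (c) we have $e_j\leq0$, and the $j$-th term equals
$$(6+e_j)w(g_j)+6k_ja_j'+{\sum}'\val(z)u(z)\leq6S_j+e_jw(g_j)\leq6S_j+e_ja_j. \qedhere$$
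\end{proof}

\section{General case}

By \cite[Theorem B]{MS} and the bound $e(R)\leq6$, it remains to decide which log canonical singularities of multiplicity at most six are semistable. Let $R$ be a singular log canonical point.

Starting from the minimal resolution, contract the forks in types $(D)$ and $(\widetilde D)$, and the three chains in type $(T)$. We obtain a surface $X$ with reduced exceptional curve $C$. Put
$$D=-C|_C,\qquad\delta=\deg D>0.$$
Here $D$ is a nef $\Q$-divisor. A contracted chain, whose self-intersections read from $C$ outward are $-b_1,\dots,-b_s$, contributes $-\frac qr\,p$ to $D$, where $r/q$ is the Hirzebruch--Jung fraction $[b_1,\dots,b_s]$ (see \cite{Pi}). Let $F^j=H^0(X,\cO_X(-jC))\subset R$.

\begin{lem}\label{graded}
The graded ring of the filtration $F^j$ is $A=\bigoplus H^0(C,\lfloor jD\rfloor)$. If every flag ideal of $A$ has $P\leq S$, then $R$ is semistable.
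\end{lem}

\begin{proof}
The quotient $\cO_X(-jC)/\cO_X(-(j+1)C)$ is $\cO_C(\lfloor jD\rfloor)$. From the list of types, $K_C+\sum(1-\frac1r)p$ has nonpositive degree on each component. So for $j\geq1$ the line bundle $\omega_C(-\lfloor jD\rfloor)$ has nonpositive degree on each component and negative total degree. Hence $H^1(C,\lfloor jD\rfloor)=0$. By the theorem on formal functions $H^1(X,\cO_X(-jC))=0$ for $j\geq1$, which gives the first assertion.

Given $I\subset R[[t]]$, take its initial ideal for the $t$-adic filtration, and then for $F^j$. This gives a flag ideal of the same colength. The $q$-th power of an initial ideal lies in the initial ideal of the $q$-th power, so the multiplicity does not decrease.
\end{proof}

Contracting the components on which $D$ has degree zero does not change $A$ in Case I below, and we do so there. Multiplicity is additive over components and is unchanged by a finite birational extension. So $P$ is a sum over the components of the normalization of $C$.

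\medskip
\textbf{Case I}: type $(E)$. Here $D$ is integral, $\dim A_j=j\delta$ for $j\geq1$, and $e(R)=\max(2,\delta)$ by \cite{La}. Suppose $\delta\leq6$.

We restrict adapted bases to each component $C_i$ of the normalization, apply Lemma \ref{integral}, and add. Assume first $\delta\geq2$, so that no $A_j$ has a base point. Level zero contributes $\frac\delta6w(1)\leq S_0$.

Level $j\geq1$ contributes $\int_0^\infty N(\lambda)\,d\lambda$, where
$$N(\lambda)=j\delta-d(\lambda)-\tfrac12\nu(\lambda).$$
Here we consider the $C_i$ on which $A_j^\lambda$ does not vanish identically. On these, $d$ is the total degree of the moving part of $A_j^\lambda$, and $\nu$ is the number of distinct base points. By (\ref{PS}) it suffices to show $\dim A_j^\lambda\leq d+\frac12\nu$.

Suppose $A_j^\lambda$ vanishes at some node. Cut $C$ at all such nodes. Each resulting chain on which $A_j^\lambda$ is nonzero has base points at its two ends, and contributes at most its moving degree plus one to the dimension. So the inequality holds. If $A_j^\lambda$ vanishes at no node, its dimension is at most $\max(d,1)$. So the inequality can fail only if $d=0$ and $\nu=1$, and then it fails by $\frac12$.

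In that situation $C$ is irreducible, and a section $g$ of least weight has divisor $kp$, with $k=j\delta\geq2$. No section vanishes at $p$ to order exactly $k-1$. So the values of $\lambda$ with $A_j^\lambda=\C g$ form an interval of length $u=u_{j,p}(k-1)=u_{j,p}(k-2)$, and the total failure is $u/2$. Take $g'$ in the frame of weight $a_j+u$ with $y_p(g')\leq k-2$. Adjoining $(gg')^{1/2}$ to the frame lowers $u_{j,p}(k-1)$ by at least $u/2$, which removes the failure.

If $\delta=1$, then $A_1$ is spanned by a section with one simple zero $p$. Take $g$ of level two in the frame with $g(p)\neq0$, and adjoin $(1\cdot g)^{1/2}$ with weight $w(1)$. Levels zero and one then contribute
$$\tfrac16w(1)+a_1+\tfrac12(w(1)-a_1)\leq S_0+S_1 .$$
The other levels are as before. So $R$ is semistable.

\medskip
\textbf{Case II}: types $(A)$ and $(D)$, and type $(\widetilde D)$ with $\delta\leq3$. For a rational singularity with fundamental cycle $Z$ we have $e(R)=2+K\cdot Z$ by \cite{Ar}. Since $Z$ contains every exceptional curve,
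\begin{equation}\label{artin}
e(R)\geq2+\sum(b_l-2),
\end{equation}
where the $-b_l$ are the self-intersections on the minimal resolution. In the present case the right side equals $\delta$ plus the number of forks.

Let $\Sigma$ be the cone $0\leq y\leq\delta x$. We divide it into $\delta$ \emph{sectors} by the rays $y=ix$, $i\in\Z$. Its two boundary rays correspond to the two ends of $C$. Let $M$ be the set of lattice points of $\Sigma$, with the points of odd level removed from each boundary ray whose end has a fork.

\begin{lem}\label{toric}
For every flag ideal there is a finitely supported function $W\geq0$ on $M$, with maximum $w(1)$ at the origin, such that
$$\sum_{z\in M}W(z)\leq S,\qquad 6P\leq\sum_{z\in M}\val(z)W(z)$$
for every triangulation with vertices in $M$ that subdivides the sectors.
\end{lem}

\begin{proof}
Suppose first that no component of $C$ has two forks. Let $\C^*$ act on the chain $C$, with the flow running from one end to the other. On a component with a fork, use this action to bring the two marked points together at the free fixed point. This is an isotrivial degeneration of $A$. It is flat, by the vanishing of $H^1$ in the proof of Lemma \ref{graded}.

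The limit algebra is $\Z^2$-graded, with one dimensional pieces indexed by $M$. Its components correspond to unions of sectors. Take the flat limit of $I$, and then an initial ideal. We obtain a monomial flag ideal with the same $S$ and no smaller $P$. Let $W$ be its weight function. On each component $P$ is the integral of the lower convex envelope of $W$, and the lemma follows.

Otherwise $C=\PP^1$, with four marked points $p_1,\dots,p_4$. Take adapted bases as frame, and put $Y^+=Y_{p_3}+Y_{p_4}$ and $Y^-=\sum_pY_p-Y^+$. The set
$$\{(x,y,\lambda):\lambda\geq m(x),\ Y^-(x,\lambda)\leq y\leq\delta x-Y^+(x,\lambda)\}$$
is the epigraph of a convex function $W$ on $\Sigma\cap\{x\leq J\}$. It vanishes near $x=J$, and we extend it by zero. Its maximum is $W(0)=w(1)$, and $P\leq\iint W$ by (\ref{energy}) and Lemma \ref{volume}. This gives the second inequality.

If $A_j^\lambda\neq0$, let $n^+$ and $n^-$ be the sums of $\min\{y_p(g):g\in A_j^\lambda\}$ over the same two groups of points. These are integers with $n^\pm\geq Y^\pm(j,\lambda)$, and they are positive if $j$ is odd. We have $\dim A_j^\lambda\leq j\delta-n^+-n^-+1$. This is at most the number of points of $M$ of level $j$ with $W\leq\lambda$. Since $M$ has $\dim A_j$ points of level $j$, the first inequality follows.
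\end{proof}

So it is enough to find an average of triangulations in which all valences are at most $6$. Identify a sector with the quadrant $\alpha,\beta\geq0$, so that the level is $\alpha+\beta$ and the $\alpha$-axis is the ray with the fork, if there is one. On $\beta\geq1$ we cut the unit squares by antidiagonals.

A triangulation of the strip $0\leq\beta\leq1$ is given by listing the apexes $(\alpha,1)$ over the successive edges on the $\alpha$-axis. These edges have length two on a ray with a fork, and length one otherwise. We use four patterns, with the following valences.
\begin{center}
\begin{tabular}{llccc}
pattern & apexes & $(0,0)$ & $(1,0)$ & $(0,1)$\\ \hline
plain & $0,1,2,3,\dots$ & $1$ & $3$ & $3$\\
sheared & $0,0,1,2,\dots$ & $1$ & $2$ & $4$\\
fork & average of $0,2,4,6,\dots$ and $1,3,5,7,\dots$ & $5/2$ & -- & $3$\\
sheared fork & average of $0,2,4,6,\dots$ and $0,1,3,5,\dots$ & $2$ & -- & $4$
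\end{tabular}
\end{center}
Every other vertex on a ray without a fork has valence $3$. All remaining vertices have valence at most $6$.

For type $(A)$ we use plain sectors. The origin has valence $\delta\leq e(R)$.

For type $(D)$ we start with a sheared fork and continue with sheared sectors. The first lattice point on each interior ray has valence $4+2$, and the origin has valence $\delta+1\leq e(R)$.

For type $(\widetilde D)$ with $\delta=2$ or $3$ we use the fork pattern at both ends, and a plain sector in between if $\delta=3$. The origin has valence $\delta+3\leq6$.

For type $(\widetilde D)$ with $\delta=1$, both axes have forks. We use antidiagonals on $\alpha,\beta\geq1$, and join $(1,1)$ to $(0,0)$, $(2,0)$ and $(0,2)$. On what remains of the two strips we average the apex sequences $2,4,6,\dots$ and $3,5,7,\dots$. The origin has valence $4$, the point $(1,1)$ has valence $7$, and all others have valence at most $6$. This suffices because $W(1,1)\leq W(0,0)$.

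So $R$ is semistable in all these cases, provided $e(R)\leq6$.

\medskip
\textbf{Case III}: type $(\widetilde D)$ with $\delta\geq4$. Take $I=F^2+tF^1+(t^2)$. Since $\dim A_1=\delta-1$, its colength is $\delta+1$. We have $I^q\subset\sum_iF^{2q-i}t^i$, so the colength of $I^q$ is at least $\sum_{j<2q}(2q-j)\dim A_j$. This gives $e(I)\geq8\delta>6(\delta+1)$, and $R$ is not semistable.

\medskip
To finish type $(\widetilde D)$, notice that $\delta\geq4$ implies $e(R)\geq6$ by (\ref{artin}). Conversely, suppose $\delta\leq3$. Apply Lemma \ref{toric} to $(A_+,t)$, which is the initial ideal of $(\m,t)$. Then $W$ equals $1$ at the origin and vanishes on the rest of $M$. With the apexes $0,2,4,\dots$ at both forks (or with the triangulation above if $\delta=1$) we get $e(R)\leq\max(\delta+2,4)\leq5$. This proves Theorem \ref{main} except for type $(T)$.

\section{Explicit study of the star-shaped singularities}

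Now $R$ has type $(T)$ and $e(R)\leq6$. We have $C=\PP^1$ and, up to linear equivalence,
$$D=bp_0-\sum_{i=1}^3\frac{q_i}{r_i}p_i,\qquad k_j=jb-\sum_{i=1}^3\Big\lceil\frac{jq_i}{r_i}\Big\rceil,\qquad\eps_{p_i}(j)=\Big\{\frac{-jq_i}{r_i}\Big\},$$
with $b\geq2$ and $r_1\leq r_2\leq r_3$. We take $p_*=p_3$. Until the last part of this section we assume $b\geq3$. Then $\delta\geq1$, every $k_j$ is nonnegative, and $k_j\geq j\delta-2\geq1$ for $j\geq3$.

We first define the \emph{basic} triangulations, in which nothing is detached. Above the collar we cut each strip between consecutive levels by parallel diagonals. At the points $p_i$ we use the shorter diagonals. So of the two vertices $v_j,v_{j+1}$, the lower lies in one triangle of the strip and the higher in two. At every other point there is no collar. There we choose the diagonals so that $v_j$ has valence $2$ for even $j$ and $4$ for odd $j$.

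At $p_i$ we triangulate the collar periodically, with period $r=r_i$. Write $(j,k,l)$ for the triangle $v_jv_kv_l$.
\begin{itemize}
\item If $\eps(j)=\{j/r\}$, we use $(j,j+1,r)$ for $0\leq j\leq r-2$.
\item If $\eps(j)=\{2j/5\}$, we use $(0,1,3)$, $(1,2,3)$, $(0,3,5)$ and $(3,4,5)$.
\end{itemize}
Every other $\eps$ that occurs comes from one of these by the reflection $j\mapsto-j$, and we use the reflected pattern. All triangles have normalized area one. In positive levels, every vertex other than $v_j$ has valence $6$.

\begin{lem}\label{basic}
The basic triangulations satisfy (a). For $j\geq1$, the valence $\val_i(j)$ of $v_j$ at $p_i$ is as follows.
\begin{itemize}
\item If $\eps(j)=\{\pm j/r\}$, it is $r+2$ when $r$ divides $j$, and $5$ otherwise.
\item If $\eps(j)=\{\pm2j/5\}$, it is $6$ when $j\equiv0$ or $\pm3 \pmod 5$, with the same sign, and $5$ otherwise.
\end{itemize}
Moreover
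\begin{equation}\label{excess}
e_0\leq e(R)-6,\qquad e_j=\sum_{i=1}^3(\val_i(j)-5)\quad(j\geq1).
\end{equation}
\end{lem}

\begin{proof}
Let $t_i(j)$ be the number of collar triangles at $v_j$, and let $\sigma_i(j)\in\{0,\pm1\}$ be the second difference of $\eps_{p_i}$. By our choice of diagonals $\val_i(j)=t_i(j)+3-\sigma_i(j)$, which gives the stated values.

Removing the collars from $\int x\delta\,\bar c$ leaves $\int\bar k\,\bar c$. So for $j\geq1$,
$$\mu_j=k_{j-1}+4k_j+k_{j+1}+\sum_it_i(j)=6k_j+\sum_i\big(t_i(j)-\sigma_i(j)\big).$$
This is the second formula in (\ref{excess}). Similarly $\mu_0=k_1+\sum t_i(0)$, and $k_1=b-3$. The number $t_i(0)$ is $1$ for $q=r-1$, it is $r-1$ for $q=1$, and it is $2$ for $r/q=5/2$ or $5/3$. In each case it equals $1+\sum(b_l-2)$, summed over the chain. So $\mu_0\leq e(R)$ by (\ref{artin}).

It suffices to check (a) across each interior edge. Above the collar it follows from the convexity of $j^2$. The same is true along the upper boundary of the collar, because $j^2$ lies on or above each of its chords at all levels outside the chord. The first collar pattern is a fan over collinear vertices, so again convexity of $j^2$ suffices. For the second pattern write $V(j)=V_p^\circ(v_j)$. The conditions are
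\begin{equation}\label{three}
\begin{gathered}
V(0)+V(2)\geq2V(1),\qquad V(1)+V(5)\geq2V(3),\\
V(0)+V(4)+V(5)\geq3V(3),
\end{gathered}
\end{equation}
and they hold for $V(j)=j^2$.
\end{proof}

For $r_3=5$ or $6$ some excesses are positive, and (b) may fail. We correct this by two modifications of $\cT_{p_3}$. Each is made of flips, in which one diagonal of a parallelogram is replaced by the other. A flip moves one unit of valence from each end of the old diagonal to an end of the new one, and the masses $\mu_j$ change accordingly.

A \emph{single flip} at a level $j$ with $\sigma_3(j)=1$ replaces $v_jv_j'$ by $v_{j-1}v_{j+1}$. We detach $v_j$ and put $\eta_j=3$. The valence of $v_j$ drops by $1$, and $e_j$ drops by $2$. The valences of $v_{j\pm1}$ and the excesses $e_{j\pm1}$ rise by $1$.

A \emph{triple flip} is defined for $\eps(j)=\{j/r\}$, $r=5,6$, at a positive multiple of $r$. We relabel this level as $0$, which changes $j^2$ only by an affine function. We replace, in this order,
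$$v_0v_0'\ \text{ by }\ v_{-1}v_1,\qquad v_{-1}v_0\ \text{ by }\ v_{-2}v_1,\qquad v_1v_1'\ \text{ by }\ v_0'v_2 .$$
We detach $v_0$ and $v_1$, and put $\eta_0=8$, $\eta_1=3$. The valence of $v_0$ drops by $2$, and those of $v_{-2},v_1,v_2$ rise by $1$. The excess $e_0$ drops by $2$, the excesses $e_{\pm2}$ rise by $1$, and the others are unchanged. For $\eps(j)=\{-j/r\}$ we use the reflected modification.

In neither modification does any other valence increase.

\begin{lem}\label{flips}
For $\eps(j)=\{\pm j/r\}$, $r=5,6$, condition (a) is preserved by single or triple flips at positive multiples of $r$. For $\eps(j)=\{2j/5\}$ it is preserved by single flips at levels congruent to $3$ modulo $10$, or else at levels congruent to $5$ modulo $10$. The reflected statement holds for $\eps(j)=\{-2j/5\}$.
\end{lem}

\begin{proof}
As before, only the edges inside the collar need to be checked.

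Let $\eps(j)=\{j/r\}$. The collar is a union of trapezoids, with one side on the line through $v_{-r},\dots,v_{-1},v_0',v_1'$ and the opposite side on the parallel line through $v_0,v_1,v_2$. Each triangle has exactly one edge on these sides. Convexity inside the trapezoid means that the increments of $V_p^\circ$ along these edges do not decrease from one triangle to the next. We put the increments on the second side in brackets. The sequences are
$$\dots,-5,-3,[-2],-1\qquad\text{and}\qquad\dots,-7,-5,[-4],-3,-1,[0],1$$
for a single and a triple flip respectively. A modification at level $-r$ lowers the first increment by $3$, or the first two by $5$ and $3$. So the sequences stay increasing.

It remains to check the edges $v_0v_1$ and, for a triple flip, $v_1v_2$. These separate two trapezoids. One opposite vertex is $v_r$, where $V_p^\circ\geq25$, and at the other $V_p^\circ\geq0$. Their midpoint lies on the line $v_0v_1$, at a level at least $1$. There the affine extension of $V_p^\circ$ along the edge is at most $4<25/2$, as required.

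Let $\eps(j)=\{2j/5\}$. The inequalities (\ref{three}) survive when any one value is raised by $3$ at a level divisible by $5$ or congruent to $3$ modulo $5$. Write $V(j')$ for the value at $v_j'$. After a flip at $3$ the new conditions are
\begin{gather*}
V(3)+V(3')\geq V(2)+V(4),\qquad V(1)+V(4)\geq V(2)+V(3),\\
V(2)+V(5)\geq V(3)+V(4).
\end{gather*}
They read $21\geq20$, $17\geq16$ and $29\geq28$. After a flip at $5$ the new conditions are
\begin{gather*}
V(5)+V(5')\geq V(4)+V(6),\qquad V(3)+V(6)\geq V(4)+V(5),\\
V(4)+V(8)\geq2V(6).
\end{gather*}
They read $53\geq52$, $45\geq44$ and $80\geq72$.
\end{proof}

Now we go through the list. We always have $e_0\leq0$, and we describe the $e_j$ for $j\geq1$ using (\ref{excess}).

\medskip
\textbf{Case I}: $(2,3,3)$, $(3,3,3)$ and $(2,3,4)$. The basic triangulations satisfy (b), and all $e_j\leq0$. So $P\leq S$ by Proposition \ref{key}.

\medskip
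\textbf{Case II}: $(2,3,6)$. The basic excess is $2$ for $j\equiv0$, it is $-1$ for $j\equiv\pm2$, and it is $0$ otherwise, modulo $6$. We perform a triple flip at every positive multiple of $6$. Then (b) holds and all $e_j\leq0$. The detached vertices have valence $6$, and their levels have excess $0$, so (c) holds. Hence $P\leq S$.

\medskip
\textbf{Case III}: $(2,3,5)$ with $q_3=1$ or $4$. Modulo $10$ the basic excess is $1$ for $j\equiv0$, it is $2$ for $j\equiv5$, it is $-1$ for the other even $j$, and it is $0$ otherwise. We perform single flips at $5,15,\dots$ and triple flips at $10,20,\dots$. Then (b) holds and all $e_j\leq0$. At the levels divisible by $10$ the detached vertex has valence $5$ and the excess is $-1$. At the other detached levels these numbers are $6$ and $0$. So (c) holds, and $P\leq S$.

\medskip
\textbf{Case IV}: $(2,3,5)$ with $q_3=2$ or $3$. By reflection it suffices to describe $q_3=3$, where $\eps(j)=\{2j/5\}$. At the levels congruent to $2,3,4,5,6$ modulo $10$ the basic excesses are $-1,1,-1,1,-1$. At the other levels they vanish. Single flips at the levels congruent to $3$, respectively $5$, change these to
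$$0,-1,0,1,-1\qquad\text{and}\qquad-1,1,0,-1,0 .$$
Both systems satisfy (b) and (c), since the detached vertices have valence $5$. The average of the two estimates given by Proposition \ref{key} has no positive coefficient. So $P\leq S$.

\medskip
\textbf{Case V}: $(2,4,4)$. The basic triangulations satisfy (a) and (b). The excess is $1$ for $j\equiv0$, it is $-1$ for $j\equiv2$, and it is $0$ otherwise, modulo $4$.

Take adapted bases, and let $f_j$ be a basis element of weight $a_j$. For each positive multiple $j$ of $4$ with $j+2\leq2J$, adjoin $G_j=(f_{j-2}f_{j+2})^{1/2}$ to the frame. The derivation of (\ref{levels}) is unchanged, where now
$$a_j'=\min\{a_j,w(G_j)\}\leq\tfrac12(a_{j-2}+a_{j+2})$$
at these levels. We claim that the $j$-th term of (\ref{levels}) is still at most $6S_j+e_ja_j'$.

It suffices to show, for $\lambda\geq a_j'$, that the vertices of level $j$ with $V_p>\lambda$ have total valence at most $6\codim A_j^\lambda$. For $\lambda\geq a_j$ this follows as before. For $\lambda<a_j$ the codimension is $k_j+1$, and there are $\lceil y_p\rceil$ such vertices at $p$, where $y_p=y_p(G_j)$. Since $jD$ is integral, we have $y_p\in\frac12\Z$ and $\sum y_p=k_j$.

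If $y_p$ is an integer, these vertices have total valence at most $6y_p$. If not, the total is at most $6y_p+3$ at $p_2$ and $p_3$, at most $6y_p+1$ at $p_1$, and at most $6y_p-1$ elsewhere. This is because $v_j$ has valence $6$, $4$ and $2$ at these points respectively. The number of points where $y_p$ is not an integer is even. So the sum over $p$ is at most $6k_j+6$, which proves the claim. We conclude that
$$6(P-S)\leq\sum_{j=4,8,\dots}\tfrac12(a_{j-2}+a_{j+2})-\sum_{j=2,6,\dots}a_j\leq0 .$$

\medskip
It remains to treat $b=2$. Then $k_1=-1$, and $k_2=1-s$, where $s$ is the number of fractions $q_i/r_i$ exceeding $\frac12$.

Suppose first $s\leq1$. One checks from the list of types that $k_3\geq0$. Since $k_{j+j'}\geq k_j+k_{j'}$, the set $\Lambda$ contains every level except $1$.

We remove the vertices of level one from the triangulations above. If $q_i/r_i\leq\frac12$, the only collar triangle at $v_1$ is $(0,1,2)$, and we delete it. Otherwise $v_1$ is the midpoint of $v_0v_2$, and we merge the two collar triangles at $v_1$, which have a common apex. For every $p$ we cut the strip $0\leq x\leq2$ so that $v_2$ lies in only one of its triangles.

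The masses do not change. Indeed the computation in Lemma \ref{basic} is valid formally with $k_1=-1$, and gives $\mu_1=0$. So the left side of (\ref{mass}), formed with the old triangulations, does not depend on $c(1)$. When $c(1)=\frac12(c(0)+c(2))$, it coincides with the one formed with the new triangulations.

For (a), the effect of the removal is to raise $V(1)$ from $1$ to $2$. This preserves all the inequalities checked above.

For (b), only level two is affected, and there is nothing to check if $k_2=0$. If $k_2=1$, only $v_2$ matters. At each $p_i$ it loses two triangles of normalized area one and gains one of normalized area two. At the other points it has valence $3$.

For (c) we need $k_j\geq1$ at the detached levels. Every detached level either appears in the following list or exceeds a level in the list by at least two, so it suffices to check these:
\begin{itemize}
\item If $r_3=5$, then $k_5=7-\lceil5q_2/3\rceil-q_3\geq1$. If also $q_3=3$, then $k_3=1$.
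\item If $r_3=6$ and $q_3=1$, then $k_5\geq2$ and $k_6\geq4$.
\item If $r_3=6$ and $q_3=5$, then $k_6=2$ and $k_7=1$.
\end{itemize}
So Cases I--V apply without change.

Suppose finally $s\geq2$. Since $\delta>0$, either $R$ is one of $E_6,E_7,E_8$, which are semistable by \cite[Theorem D]{MS}, or the fractions are $(\frac13,\frac23,\frac23)$ or $(\frac12,\frac23,\frac35)$. In these last two cases $\Lambda=\{0,3,4,5,\dots\}$. We remove the vertices of levels one and two, and cut the strip $0\leq x\leq3$ so that $v_3$ lies in only one of its triangles.

For $(\frac13,\frac23,\frac23)$ we delete the collars over $[0,3]$. Formally $\mu_1=\mu_2=0$, so taking $c$ affine on $[0,3]$ shows as above that the masses do not change. We have $k_3=1$. The vertex $v_3$ receives valence $3$ from the left and at most $3$ from the right. So Proposition \ref{key} gives $P\leq S$.

For $(\frac12,\frac23,\frac35)$ we have $k_3=k_4=k_5=0$ and $k_6=1$. The collar triangles with a vertex of level at most five are now
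\begin{gather*}
(0,3,4),\ (4,5,6)\ \text{ at }p_1;\qquad(3,4,6),\ (4,5,6)\ \text{ at }p_2;\\
(0,3,5),\ (3,4,5),\ (5,6,8),\ (5,8,10)\ \text{ at }p_3 .
\end{gather*}
The first has normalized area two, and the others have normalized area one. This gives
$$(\mu_0,\mu_3,\mu_4,\mu_5)=(3,5,6,7),\qquad(e_0,e_3,e_4,e_5)=(-3,-1,0,1),$$
and the higher levels are as before. We perform the flips of Case IV only from level $13$ on, where $k_{13}=2$ and $k_{15}=3$. Condition (a) holds as before, and (b) is vacuous up to level five. Averaging the two estimates, we get
$$6(P-S)\leq a_5-3a_0\leq0,$$
because $a_0=w(1)$ is the largest weight.

By Lemma \ref{graded}, every singularity of type $(T)$ with $e(R)\leq6$ is semistable. This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{KSZ}

\bibitem[Ar]{Ar} M. Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. 88 (1966).

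\bibitem[KSZ]{KSZ} M. Kapranov, B. Sturmfels and A. Zelevinsky, \emph{Chow polytopes and general resultants}, Duke Math. J. 67 (1992).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} H. Laufer, \emph{On minimally elliptic singularities}, Amer. J. Math. 99 (1977).

\bibitem[Le]{Le} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4 (1960).

\bibitem[MS]{MS} L. Ma and I. Smirnov, \emph{Lech--Mumford constant and stability of local rings}, arXiv:2508.19893.

\bibitem[Mu]{Mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[Od]{Od} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. 177 (2013).

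\bibitem[Pi]{Pi} H. Pinkham, \emph{Normal surface singularities with $\C^*$ action}, Math. Ann. 227 (1977).

\bibitem[Sh]{Sh} J. Shah, \emph{Stability of two-dimensional local rings. I}, Invent. Math. 64 (1981).

\bibitem[SS]{SS} J. Sun and S. Sun, \emph{Projective embedding of log Riemann surfaces and K-stability}, arXiv:1605.01089.

\bibitem[WX]{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).

\end{thebibliography}

\end{document}
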